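# Tight Bounds for Randomized Greedy Carpooling on Arbitrary Request Sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the carpool problem, also known as online edge orientation. Pairs out of $n$ people arrive one after another, and one member of each pair has to drive. Everybody should drive on about half of their rides.

The natural rule is greedy: the person who is further behind drives. Every deterministic rule can be forced to an unfairness of order $n$. Ajtai, Aspnes, Naor, Rabani, Schulman and Waarts (SODA 1995) conjectured that greedy does far better if ties are broken at random and the requests are fixed in advance. To our knowledge, no sublinear bound has been proved, even when the pairs are edges of a path or a star.

We prove the conjecture. For every request sequence, of any length, the expected unfairness of randomized greedy is at most $2.4\log n+2$. This is tight up to a constant factor. The proof extends the local divergence method of Sauerwald and Sun from linear load balancing protocols to a class of non-linear ones.

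## 1 Introduction

Suppose that $n$ colleagues share rides to work. Each day two of them travel together, and one of the two must be chosen to drive before later rides are known. The *imbalance* of a person is the number of rides as driver minus the number of rides as passenger. The *unfairness* is the largest absolute imbalance. In graph terms, edges arrive online and must be oriented so that every in-degree stays close to the corresponding out-degree.

The *greedy rule* lets the person with the smaller imbalance drive. It keeps one integer per person and has no parameters. *Randomized greedy* (also called global random greedy) breaks ties by fair coins. We consider an *oblivious* adversary, who knows the rule but fixes the requests without seeing the coins.

Fagin and Williams [8] introduced the problem, for groups of any size, and proved that the unfairness of greedy is bounded in terms of $n$ alone. For deterministic rules the optimal bound is $\Theta(n)$, and greedy attains it [1, 6].

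Ajtai et al. [1] reduced the general problem to the case of pairs and began the study of randomized rules. They gave a rule with expected unfairness $O(\sqrt{n\log n})$, and a lower bound of $\Omega((\log n)^{1/3})$ for all rules. They also showed that greedy has expected unfairness $\Theta(\log\log n)$ on uniformly random pairs. For arbitrary sequences, they conjectured that randomized greedy has (poly)logarithmic unfairness.

Fiat et al. [9] proved a lower bound of $\Omega(\log n)$ for randomized greedy. They left open whether its unfairness is $o(n)$, even on a star or a path. Gupta et al. [11] obtained a bound polylogarithmic in $n$ and the number $T$ of requests when these are random edges of an expander. For other graphs they changed the algorithm, running separate copies of greedy on the parts of an expander decomposition.

Other algorithms come from online discrepancy theory. The self-balancing walk of Alweiss, Liu and Sawhney [2] achieves $O(\log(nT))$, and the algorithm of Kulkarni, Reis and Rothvoss [12] achieves $O(\sqrt{\log(nT)})$. These results show that better rules than greedy exist, but they give no bound for greedy itself.

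A related process is graphical two-choice allocation [3, 16], which compares raw loads instead of imbalances. There greedy has a gap of $\Omega(\sqrt n)$ on the cycle, even for random requests [15].

**Our Results.** Let $U_T$ be the unfairness after $T$ requests.

**Theorem 1.1.** *Consider randomized greedy on pairs out of $n\ge2$ people.*

1. *For every fixed request sequence, every $T$ and every $r\geq0$,*
$$\Pr[\,U_T\ge 2.4\log n+r\,]\le 2e^{-r}.$$
*In particular, $\mathbf E[U_T]\le 2.4\log n+2$.*
2. *There are a constant $c>0$ and, for each large $n$, a sequence of $T=O(n^2)$ requests for which $U_T\ge c\log n$ with probability $1-o(1)$.*

The first statement is our main result. By conditioning, it also covers random requests that are independent of the coins, such as random edges of an arbitrary graph. The lower bound of order $\log n$ is due to Fiat et al. [9], and we include a proof to keep the paper self-contained.

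The upper bound follows from a concentration inequality for groups of any size (Theorem 4.5): each person's number of drives stays within $O(\log n)$ of its expectation. For pairs, this expectation is the fair share. For larger groups it need not be, and the unfairness can then be $\Omega(n)$ (Theorem 6.1).

| Rule | Requests | Unfairness | Reference |
|---|---|---|---|
| best deterministic | arbitrary | $\Theta(n)$ | [1, 6] |
| best randomized | oblivious | $\Omega((\log n)^{1/3})$, $O(\sqrt{\log(nT)})$ | [1], [12] |
| greedy | uniform pairs | $\Theta(\log\log n)$ | [1] |
| greedy | random edges of an expander | $\operatorname{polylog}(nT)$ | [11] |
| randomized greedy | random edges of any graph | $O(\log n)$ | Theorem 1.1 |
| randomized greedy | oblivious | $\Omega(\log n)$, $O(n)$ | [9], [1] |
| randomized greedy | oblivious | $\Theta(\log n)$ | Theorem 1.1 |

*Table 1: Previous and new bounds for requests that are pairs.*

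**Our Techniques.** We start from the analysis of discrete load balancing by Sauerwald and Sun [17]. There the deviation of a load from its mean is a martingale, whose increments are differences of probabilities that a token is routed to the node in question. The squares of these differences add up to the squared *local 2-divergence*. Sauerwald and Sun bound this sum for every sequence of matchings by charging each term to the change of one bounded potential of the routing probabilities.

Their argument uses linearity, since the routing probabilities are entries of a fixed matrix product. Greedy reacts only to the sign of a difference, so no such matrix exists. We recover the argument in three steps.

First, we run $n+1$ copies of the process with the same coins, consecutive copies differing by one token. The $n$ tokens always sit on distinct people. Second, in every round at least one copy has no tie and ignores the coin. A coin can therefore change the predicted load of a person only by revealing something about *which token ends at that person*. Third, the entropy of this token's label serves as the potential, so all coins together reveal at most $\log n$.

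The coupling is a multi-class form of the basic coupling of particle systems [13]. Bounding the variation of posterior distributions by entropy is familiar from repeated games [14]. We pass from entropy to tail bounds by Herbst's argument [5].

**Organization.** Section 2 defines the model and isolates the properties we need. Section 3 introduces the tokens. Section 4 bounds the local divergence and derives the concentration inequality. Section 5 proves Theorem 1.1, and Section 6 treats larger groups and load balancing with bounded capacities.

**Basic Notations.** Let $V=\{1,\dots,n\}$. We write $e_w$ for the $w$-th unit vector and $\mathbf 1$ for the all-ones vector. Logarithms are natural, and $h(s)=-s\log s-(1-s)\log(1-s)$ is the binary entropy. All probability spaces in Sections 2–4 are finite.

## 2 The Carpool Model

### 2.1 Greedy Allocation

Fix an initial vector $y_0\in\mathbb Z^n$, non-empty requests $R_1,\dots,R_T\subseteq V$, and offsets $s_1,\dots,s_T\in\mathbb R^n$. In round $t$, the *score* of person $w$ is $y_{t-1}(w)-s_t(w)$. We select a member of $R_t$ of minimum score and increase its counter by one. Ties are broken by a uniformly random linear order $\omega_t$ of $R_t$, chosen independently in each round. We call this process *greedy allocation*.

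The carpool rule is the case where $y_0=0$, the counters count drives, and
$$s_t(w)=\sum_{r<t:\ w\in R_r}\frac1{|R_r|}$$
is the fair share accumulated so far. Zero offsets give multiple-choice allocation with a fixed sequence of choices.

### 2.2 The Case of Pairs

If all requests are pairs, the imbalance after round $t$ is
$$x_t(w)=2\big(y_t(w)-s_{t+1}(w)\big).$$
A request $\{u,v\}$ raises the smaller of the two imbalances by one and lowers the larger by one. We have $U_T=\max_w|x_T(w)|$.

**Observation 2.1.** *For pairs, $x_T(w)=2\big(y_T(w)-\mathbf E[y_T(w)]\big)$ for every $w$.*

*Proof.* Reversing all tie-breaking orders replaces $x_t$ by $-x_t$, by induction on $t$. Hence $\mathbf E[x_T(w)]=0$. The claim follows because the offsets are deterministic. ∎

### 2.3 Admissible Processes

A *chain* is a sequence $y^0,\dots,y^n\in\mathbb Z^n$ such that each $y^j-y^{j-1}$ is a unit vector and $y^n=y^0+\mathbf 1$. These $n$ unit vectors are necessarily distinct.

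**Definition 2.2.** Let $y_0\in\mathbb Z^n$ be fixed and $y_t=f_t(y_{t-1},\omega_t)$, where the maps $f_t$ are fixed and the $\omega_t$ are independent and take finitely many values. The process is *admissible* if the following hold for every $t$.

- **(A1)** $f_t(y+e_w,\omega)-f_t(y,\omega)$ is a unit vector for all $y,w,\omega$.
- **(A2)** $f_t(y+\mathbf 1,\omega)=f_t(y,\omega)+\mathbf 1$ for all $y,\omega$.
- **(A3)** Every chain has a member $y^j$ for which $f_t(y^j,\omega)$ does not depend on $\omega$.

**Lemma 2.3.** *Greedy allocation is admissible.*

*Proof.* For (A1), fix the order $\omega$. If $w$ is not selected in state $y$, then raising its score does not change the selection, and the difference is $e_w$. If $w$ is selected in state $y$ and $w'$ is selected in state $y+e_w$, then the difference is $(y+e_w+e_{w'})-(y+e_w)=e_{w'}$.

Property (A2) holds because only comparisons of scores are used.

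For (A3), let $m$ be the minimum score on $R_t$ in state $y^0$, and let $R^*\subseteq R_t$ be the set attaining it. Along the chain, each person is raised exactly once. Let $w$ be the last member of $R^*$ to be raised, say between $y^j$ and $y^{j+1}$. In state $y^j$, person $w$ has score $m$, and all other members of $R_t$ have a larger score. So $w$ is selected for every $\omega$. ∎

## 3 Token-Based Analysis via Coupling

In Sections 3 and 4 we fix an admissible process, a final round $T$ and a person $z$. Put $Y=y_T(z)$, and let $\mathcal F_t$ be generated by $\omega_1,\dots,\omega_t$.

For $0\le j\le n$, define *copy $j$* by
$$y^j_0=y_0+e_1+\dots+e_j,\qquad y^j_t=f_t(y^j_{t-1},\omega_t).$$
All copies use the same $\omega_t$, and copy $0$ is the original process.

**Lemma 3.1.** *For every $t$, the vectors $y_t^0,\dots,y_t^n$ form a chain. Consequently, there is a random variable $J\in\{1,\dots,n\}$ such that*
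$$y^j_T(z)=Y+\mathbb 1\{J\le j\}\qquad\text{for all }0\le j\le n.\tag{3.1}$$

We regard $y^j_t-y^{j-1}_t$ as the location of *token $j$*. Every person then holds exactly one token, and $J$ is the label of the token that $z$ holds at the end.

*Proof.* The initial vectors form a chain. In each round, (A1) keeps consecutive differences equal to unit vectors, and (A2) preserves $y^n_t=y^0_t+\mathbf 1$. Let $J$ be the unique index with $y_T^J-y_T^{J-1}=e_z$. ∎

The next lemma says that every round is irrelevant to one of the copies. It is the step that needs the requests to be fixed in advance.

**Lemma 3.2.** *For every $1\le t\le T$ there is an $\mathcal F_{t-1}$-measurable index $j_t\in\{0,\dots,n\}$ with the following property. For any $g\colon\mathbb Z^n\to\mathbb R$, the martingales $G^j_t=\mathbf E[\,g(y^j_T)\mid\mathcal F_t\,]$ satisfy*
$$G^{j_t}_t=G^{j_t}_{t-1}.$$

*Proof.* Fix $\omega_1,\dots,\omega_{t-1}$. By Lemma 3.1 and (A3), there is an index $j$ for which $y^j_t$ does not depend on $\omega_t$. Let $j_t$ be the smallest such index.

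The vector $y^j_T$ is a fixed function of $y^j_t$ and $\omega_{t+1},\dots,\omega_T$, and the latter variables are independent of $\mathcal F_t$. So $G^j_t$ is a function of $y^j_t$ alone. For $j=j_t$ it therefore takes the same value for every $\omega_t$, and equals its average $G^j_{t-1}$. ∎

## 4 Local Divergence and Concentration

Since the indices $j_t$ change from round to round, no single copy is deterministic. We measure the cost of passing from copy $j_t$ back to copy $0$. We do so under an arbitrary measure, because we will later reweight the coins.

**Definition 4.1 (Local Divergence).** Let $\mathbf Q$ be a probability measure on $(\omega_1,\dots,\omega_T)$ with the same support as the original one. Put
$$a_t=\mathbf Q[\,J\le j_t\mid\mathcal F_{t-1}\,],\qquad b_t=\mathbf Q[\,J\le j_t\mid\mathcal F_t\,].$$
The *local divergence* under $\mathbf Q$ is
$$\Psi(\mathbf Q)=\sum_{t=1}^T\mathbf E_{\mathbf Q}\big[\,h(a_t)-h(b_t)\,\big].$$

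Since $j_t$ is $\mathcal F_{t-1}$-measurable, we have $\mathbf E_{\mathbf Q}[\,b_t\mid\mathcal F_{t-1}\,]=a_t$.

**Theorem 4.2.** *For every admissible process, every $T$ and every $\mathbf Q$, we have $\Psi(\mathbf Q)\le\log n$.*

As in the linear case [17], the bound does not depend on the sequence of operations or on its length, and the proof is a telescoping sum.

*Proof.* Define the potential
$$\Phi_t=-\sum_{j=1}^n\mathbf Q[J=j\mid\mathcal F_t]\,\log\mathbf Q[J=j\mid\mathcal F_t].$$
Then $\Phi_0\le\log n$ and $\Phi_T=0$.

Condition on $\omega_1,\dots,\omega_{t-1}$, which makes $j_t$ a constant. Under this conditional law, the expectation of $\Phi_{t-1}-\Phi_t$ is the mutual information between $\omega_t$ and $J$. The expectation of $h(a_t)-h(b_t)$ is the mutual information between $\omega_t$ and $\mathbb 1\{J\le j_t\}$. The indicator is a function of $J$, so by the data processing inequality [7],
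$$\mathbf E_{\mathbf Q}[\,h(a_t)-h(b_t)\,]\le\mathbf E_{\mathbf Q}[\,\Phi_{t-1}-\Phi_t\,].$$
Summing over $t$ completes the proof. ∎

**Remark 4.3.** Let $\mathbf Q$ be the original measure and $M_t=\mathbf E[Y\mid\mathcal F_t]$. Lemma 3.2 with $g(y)=y(z)$, together with (3.1), gives $M_t-M_{t-1}=a_t-b_t$. Since $h''\le-4$,
$$\operatorname{Var}[Y]=\sum_t\mathbf E[(b_t-a_t)^2]\le\tfrac12\Psi(\mathbf Q)\le\tfrac12\log n.$$
This sum of squares is the counterpart of the squared local 2-divergence.

A variance bound is too weak for a union bound over $n$ people. We therefore apply Theorem 4.2 to exponentially tilted measures. Let $\Lambda(\lambda)=\log\mathbf E[e^{\lambda Y}]$.

**Lemma 4.4.** *For every $\lambda\in\mathbb R$,*
$$\lambda\Lambda'(\lambda)-\Lambda(\lambda)\le\sinh^2(\lambda/2)\cdot\log n.$$

*Proof.* Let $\mathbf Q$ have density $e^{\lambda Y-\Lambda(\lambda)}$ with respect to the original measure. Put $F_t=\mathbf E[e^{\lambda Y}\mid\mathcal F_t]$ and $\kappa=e^\lambda-1$. By (3.1) and Bayes' rule,
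$$\mathbf E\big[\,e^{\lambda y^j_T(z)}\mid\mathcal F_t\,\big]=\mathbf E\big[\,e^{\lambda Y}(1+\kappa\,\mathbb 1\{J\le j\})\mid\mathcal F_t\,\big]=F_t\cdot\big(1+\kappa\,\mathbf Q[J\le j\mid\mathcal F_t]\big).$$
Lemma 3.2 with $g(y)=e^{\lambda y(z)}$ now yields $F_t(1+\kappa b_t)=F_{t-1}(1+\kappa a_t)$, that is,
$$\log F_t-\log F_{t-1}=\log(1+\kappa a_t)-\log(1+\kappa b_t).\tag{4.1}$$

Write $\theta=\sinh^2(\lambda/2)=\kappa^2/(4e^\lambda)$. We claim that
$$\varphi(s)=\theta\,h(s)-\log(1+\kappa s)$$
is concave on $[0,1]$. Indeed, $(1+\kappa s)^2=\big((1-s)+e^\lambda s\big)^2\ge4e^\lambda s(1-s)$, so for $0<s<1$,
$$\varphi''(s)=-\frac{\theta}{s(1-s)}+\frac{\kappa^2}{(1+\kappa s)^2}\le0.$$
Jensen's inequality gives $\mathbf E_{\mathbf Q}[\varphi(b_t)]\le\mathbf E_{\mathbf Q}[\varphi(a_t)]$. By (4.1), this is the same as
$$\mathbf E_{\mathbf Q}[\,\log F_t-\log F_{t-1}\,]\le\theta\cdot\mathbf E_{\mathbf Q}[\,h(a_t)-h(b_t)\,].$$

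Now sum over $t$. The right-hand side becomes $\theta\,\Psi(\mathbf Q)$, which is at most $\theta\log n$ by Theorem 4.2. Since $\log F_T=\lambda Y$ and $\log F_0=\Lambda(\lambda)$, the left-hand side becomes
$$\lambda\,\mathbf E_{\mathbf Q}[Y]-\Lambda(\lambda)=\lambda\Lambda'(\lambda)-\Lambda(\lambda).\qquad∎$$

Lemma 4.4 and Herbst's argument (Lemma A.1) give the concentration inequality.

**Theorem 4.5.** *For every admissible process, every $T$, every $z\in V$ and every $\lambda\in\mathbb R$,*
$$\mathbf E\Big[\exp\big(\lambda\,(y_T(z)-\mathbf E[y_T(z)])\big)\Big]\le n^{\sinh^2(\lambda/2)}.$$

## 5 Proof of the Main Theorem (Theorem 1.1)

### 5.1 The Upper Bound

By Lemma 2.3, Theorem 4.5 applies to randomized greedy. With Observation 2.1, it gives
$$\mathbf E\big[e^{\lambda x_T(z)}\big]\le n^{\sinh^2\lambda}\qquad\text{for all }z\in V,\ \lambda\in\mathbb R.\tag{5.1}$$
Take $\lambda=\pm1$ and note that $\sinh^2 1<1.4$. Markov's inequality and a union bound over people and signs yield
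$$\Pr[\,U_T\ge2.4\log n+r\,]\le2n\cdot n^{1.4}\cdot e^{-2.4\log n-r}=2e^{-r}.$$
Integrating over $r$ gives $\mathbf E[U_T]\le2.4\log n+1+\log2$. This proves the first statement of Theorem 1.1. ∎

Larger values of $\lambda$ control all rounds at once.

**Corollary 5.1.** *Let $L=\log(nT)/\log n$. For every fixed sequence of $T$ pairs, with probability at least $1-2/(nT)$,*
$$\max_{t\le T}U_t\le\frac{6\log(nT)}{\log(4L)}.$$
*In particular, the unfairness stays $O(\log n)$ throughout any sequence of polynomial length.*

*Proof.* Choose $\lambda>0$ with $\sinh^2\lambda=L$, so that $\lambda\ge\frac12\log(4L)$ and $n^L=nT$. By (5.1) and a union bound, the maximum reaches $k$ with probability at most $2(nT)^2e^{-\lambda k}$. Take $k=3\log(nT)/\lambda$. ∎

### 5.2 The Lower Bound

The construction repeatedly raises a prescribed part of a group of equals by one.

**Lemma 5.2.** *There are constants $p_0\in(0,1)$ and $K_0$ with the following property. Let $K\ge K_0$ be a multiple of $8$, and suppose that $2K+4$ given people have the same imbalance. Then there is a fixed sequence of $O(K^3)$ requests among them after which, with probability at least $p_0$, a prescribed set of $K/8$ of them have all gained exactly one.*

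*Proof.* We may assume that the common imbalance is $0$. Call the people $u_1,\dots,u_K$, $v_1,\dots,v_K$ and $\alpha,\alpha',\beta,\beta'$.

First request $\{u_1,u_2\},\{u_3,u_4\},\dots$, and do the same for the $v_i$. Each of the two rows now has $K/2$ entries $+1$ and $K/2$ entries $-1$. Then perform $K^2$ phases, each consisting of two steps.

1. Request $\{\alpha,\beta\}$, $\{\alpha',\beta'\}$, $\{\alpha,\alpha'\}$ and $\{\beta,\beta'\}$, in this order.
2. For $\gamma=\alpha,\alpha'$ in turn and for $i=1,\dots,K$, request $\{\gamma,u_i\}$ twice in succession. Do the same for $\beta,\beta'$ with the $v_i$.

Suppose that $\alpha,\alpha',\beta,\beta'$ start phase $r$ at zero. The coins of the first two requests give $\alpha$ and $\alpha'$ independent random signs. Let $\xi_r\in\{-1,0,1\}$ be the average of these signs. After Step 1, the imbalances of $\alpha,\alpha'$ are $2\xi_r$ and $0$ in some order. Those of $\beta,\beta'$ are $-2\xi_r$ and $0$ in some order.

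A double request changes nothing if the two imbalances differ by one. It turns $(2,-1)$ into $(0,1)$, and $(-2,1)$ into $(0,-1)$. So if $\xi_r\ne0$, Step 2 changes the first entry $-\xi_r$ of the $u$-row to $\xi_r$ and returns $\alpha,\alpha'$ to zero, provided such an entry exists. The $v$-row behaves in the same way with signs reversed.

Let $S_r=\xi_1+\dots+\xi_r$, where the $\xi_r$ are defined from the coins in all phases. The required entries exist as long as $|S_r|\le K/2$. By Lemma A.2, with probability at least $p_0$,
$$\Big|S_r-\frac{5r}{16K}\Big|<\frac K{16}\qquad\text{for all }r\le K^2.$$
Assume this event. Then $|S_r|<3K/8$ throughout, so every phase works as described. Moreover, $S_{K^2}>K/4$, and $S_{r'}-S_r<K/8$ whenever $r'\le r$.

Let $c_r$ be the number of entries $-1$ among $u_1,\dots,u_{K/4}$ after phase $r$. A phase with $\xi_r=1$ lowers this number by one if it is positive. A phase with $\xi_r=-1$ raises it by at most one. Since $c_0\le K/4<S_{K^2}$, we have $c_{r_0}=0$ for some $r_0$.

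For $r\ge r_0$, let $r'\le r$ be the last index with $c_{r'}=0$. Then $c_r\le S_{r'}-S_r<K/8$. An entry $u_i$ can turn from $+1$ to $-1$ only when $u_1,\dots,u_{i-1}$ are all $-1$. Hence the entries with $K/8<i\le K/4$ remain $+1$ from phase $r_0$ on. ∎

We now prove the second statement of Theorem 1.1. Take $K_0$ to be a multiple of $8$ and put $K_i=32^iK_0$. With probability at least $p_0$, Lemma 5.2 turns $4K_i$ people of equal imbalance into $K_i/8=4K_{i-1}$ prescribed people whose imbalance is one higher. Starting from $4K_k$ people, $k$ applications produce imbalance $k$ with probability at least $p_0^k$.

Let $k$ be the largest integer with $4K_k\le n^{1/3}$ and $p_0^k\ge n^{-1/3}$, so that $k=\Omega(\log n)$. Run the construction on $\lfloor n^{2/3}\rfloor$ disjoint groups. Each group uses $O(n)$ requests. The groups use disjoint sets of coins, so all of them fail with probability at most
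$$\big(1-n^{-1/3}\big)^{\lfloor n^{2/3}\rfloor}=o(1).\qquad∎$$

## 6 Other Models

### 6.1 Larger Groups

Theorem 4.5 holds for requests of any size, but Observation 2.1 is special to pairs. The next result shows that this restriction in Theorem 1.1 is necessary.

**Theorem 6.1.** *If groups of arbitrary size are allowed, there is a fixed request sequence after which, with probability at least $2/3$, the number of drives of some person differs from the fair share by $\Omega(n)$.*

*Proof.* Recall that a score is the number of drives minus the fair share. Let $m=\lfloor(n-3)/6\rfloor$, and call a person *fresh* if they have not yet been requested.

Request a triple. With probability $2/3$, a prescribed member $p$ does not drive and gets score $-1/3$. Assume this event. No further ties will occur, so all later scores are known in advance.

Pair $p$ with $2m$ fresh people in turn. The score of $p$ alternates between $-1/3$ and $1/6$. This produces $m$ known people $d_1,\dots,d_m$ of score $-1/2$.

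Take fresh people $w_1,\dots,w_m$, and $3m$ more as padding. For $i=1,\dots,m$, request a group of size $3m$ that consists of $d_i$, the people $w_1,\dots,w_i$, and padding. All members other than $d_i$ have score at least $-1/3$, so $d_i$ drives. At the end, the $w_j$ have the scores $-\frac1{3m},\dots,-\frac m{3m}$, which are distinct modulo $1/2$.

Finally, as long as the scores of two of the $w_j$ differ by some $\delta<1/2$, request this pair. Scores modulo $1/2$ are preserved, so $\delta\neq0$. The request raises the sum of squared scores by $1/2-\delta\ge1/(6m)$. After finitely many requests, either some score has absolute value at least $m$, or all $m$ scores are pairwise at least $1/2$ apart. In both cases some score has absolute value at least $(m-1)/4$. ∎

### 6.2 Load Balancing with Bounded Capacities

In the protocol of [17], matched nodes average their loads and a coin assigns the excess token. If links have bounded capacity, as in the single-token models of [10], the expected transfer is no longer linear in the loads.

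Fix any sequence of edges $\{u_t,v_t\}$ with capacities $B_t\in\mathbb N$; a matching is treated edge by edge. In round $t$, let $\delta=y_{t-1}(u_t)-y_{t-1}(v_t)$ and let $\omega_t\in\{0,1\}$ be a fair coin. Move
$$\tau=\max\Big\{-B_t,\ \min\Big\{B_t,\ \Big\lfloor\frac{\delta+\omega_t}2\Big\rfloor\Big\}\Big\}$$
tokens from $u_t$ to $v_t$, where a negative value means the opposite direction.

**Theorem 6.2.** *For every initial load vector, every such sequence, every $T$ and every $r\ge0$,*
$$\Pr\Big[\max_w\big|y_T(w)-\mathbf E[y_T(w)]\big|\ge1.2\log n+r\Big]\le2e^{-2r}.$$

*Proof.* Raising $\delta$ by one raises $\tau$ by $0$ or $1$, which gives (A1). Property (A2) holds because $\tau$ depends on the loads only through $\delta$. In any chain, two consecutive members differ by $e_{u_t}$. One of them has even $\delta$, and for this member $\tau$ does not depend on the coin. This is (A3). Now apply Theorem 4.5 with $\lambda=\pm2$ and take a union bound. ∎

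Without capacities, [17] gives the stronger bound $O(\sqrt{\log n})$. By Theorem 1.1, such a bound cannot hold for all admissible processes.

## A Auxiliary Inequalities

The first lemma is a form of Herbst's argument [5].

**Lemma A.1.** *Let $Y$ take finitely many values and let $\Lambda(\lambda)=\log\mathbf E[e^{\lambda Y}]$. Suppose that $\lambda\Lambda'(\lambda)-\Lambda(\lambda)\le H\sinh^2(\lambda/2)$ for all $\lambda\in\mathbb R$ and some $H\ge0$. Then $\Lambda(\lambda)-\lambda\,\mathbf E[Y]\le H\sinh^2(\lambda/2)$ for all $\lambda\in\mathbb R$.*

*Proof.* The hypothesis is unchanged if $Y$ is replaced by $-Y$, so assume $\lambda>0$. The function $\Lambda(s)/s$ tends to $\mathbf E[Y]$ as $s\to0$, and its derivative is $(s\Lambda'(s)-\Lambda(s))/s^2$. Since $\sinh(s/2)/s$ is increasing for $s>0$,
$$\frac{\Lambda(\lambda)}\lambda-\mathbf E[Y]\le H\int_0^\lambda\frac{\sinh^2(s/2)}{s^2}\,ds\le\frac{H\sinh^2(\lambda/2)}{\lambda}.\qquad∎$$

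**Lemma A.2.** *Let $S_r$ be a random walk from $0$ with independent steps that equal $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. There are $p_0\in(0,1)$ and $K_0$ such that, for all integers $K\ge K_0$,*
$$\Pr\Big[\,\Big|S_r-\frac{5r}{16K}\Big|<\frac K{16}\ \text{ for all }r\le K^2\Big]\ge p_0.$$

*Proof.* By Donsker's theorem [4], the linear interpolation of $r/K^2\mapsto S_r/K$ converges in law in $C[0,1]$ to a Brownian motion with variance parameter $1/2$. The paths at uniform distance less than $1/16$ from $t\mapsto5t/16$ form an open set, which has positive probability for this Brownian motion. The portmanteau theorem gives the claim. ∎
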